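\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fp}{\mathfrak{p}}\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fI}{\mathfrak{I}}\newcommand{\bh}{\mathbf{h}}\newcommand{\bP}{\mathbf{P}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\PS}{\mathrm{PS}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\End}{\mathrm{End}}
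\newcommand{\Tor}{\mathrm{Tor}}\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\cind}{\text{c-}\mathrm{Ind}}
\newcommand{\Eig}{\mathrm{Eig}}\newcommand{\alg}{\pi_{\mathrm{alg}}}\newcommand{\wt}{\widetilde}

\begin{document}
\title{\textbf{$p$-adic Hodge parameters in the completed cohomology\\ of $\GL_n$ over CM fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_n$ over a CM field $F$ of degree at least $4$, with no self-duality assumed. Let $p$ split completely in $F$, and suppose that the $p$-adic Galois representation of $\Pi$ is crystalline, generic and non-critical at two conjugate places $v,v^c$ above $p$. Under Taylor--Wiles hypotheses, we prove that the completed cohomology complex of $\GL_n/F$ determines the Hodge filtration at $v$. More precisely, the cohomology class of $\Pi$ extends to a Hecke eigenclass with coefficients in Ding's locally analytic representation $\pi_1(D')$ if and only if $D'$ is the $(\varphi,\Gamma)$-module of $\Pi$ at $v$.
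\end{abstract}

\tableofcontents

\section{Introduction}

Let $n\geq3$, and let $r$ be an $n$-dimensional crystalline representation of $\Gal_{\Q_p}$ with distinct Hodge--Tate weights $\bh$ and distinct Frobenius eigenvalues $\alpha$. The classical local Langlands correspondence turns $(\alpha,\bh)$ into a locally algebraic representation $\alg$ of $G=\GL_n(\Q_p)$. It forgets the position of the Hodge flag relative to the Frobenius eigenlines. This position is the \emph{$p$-adic Hodge parameter} of $r$, and it varies in a space of dimension $(n-1)(n-2)/2$. The $p$-adic Langlands program predicts that completed cohomology remembers it.

Ding \cite{Di} confirmed this for definite unitary groups, when $r$ is generic and non-critical. He starts from a locally analytic representation $\pi(\alpha,\bh)$ with socle $\alg$. To $D=D_{\mathrm{rig}}(r)$ he attaches a subspace
\[\ker(t_D)\subset\mathbb{E}:=\Ext^1_G(\alg,\pi(\alpha,\bh))\]
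which determines $D$. He then embeds the corresponding extension $\pi_1(D)$ in the space of $p$-adic automorphic forms. Breuil--Ding \cite{BD} studied critical filtrations, and He \cite{He1,He2} studied potentially crystalline and semistable representations.

The global Galois representations in these works are conjugate self-dual. The proofs use that $p$-adic automorphic forms on a definite group form an injective representation of $\GL_n(\Z_p)$. In this paper we remove the self-duality, and work with the locally symmetric spaces of $\GL_n$ over a CM field $F$. These are not algebraic varieties. A cusp form contributes to every degree in $[q_0,q_0+l_0]$, where
\[q_0=[F^+:\Q]\,n(n-1)/2,\qquad l_0=[F^+:\Q]\,n-1,\]
and classical points are not expected to be dense in the eigenvarieties.

Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb{A}_F)$. Let $\rho:\Gal_F\to\GL_n(E)$ be its $p$-adic Galois representation, and fix a place $v\mid p$. We assume the following throughout.

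\begin{hyp}\label{hyp}
\begin{itemize}
\item[(a)] $F$ contains an imaginary quadratic field, $F^+\neq\Q$, and $p>n^2+1$ splits completely in $F$.
\item[(b)] $\bar\rho$ is absolutely irreducible and decomposed generic, $\bar\rho(\Gal_{F(\zeta_p)})$ is enormous, and some element of $\Gal_F\setminus\Gal_{F(\zeta_p)}$ has scalar image. These are the residual hypotheses of \cite{ACC}.
\item[(c)] $\Pi$ is unramified above $p$, and the crystalline representations $\rho_v$ and $\rho_{v^c}$ are generic and non-critical.
\end{itemize}
\end{hyp}

Put $G=\GL_n(F_v)$ and $D=D_{\mathrm{rig}}(\rho_v)$. Let $\T$ be the unramified Hecke algebra, and let $\fp\subset\fm$ be its ideals attached to $\rho$ and $\bar\rho$. Let $\wt C$ be the complex of chains completed at $v$ and localized at $\fm$, with the level and weight of $\Pi$ away from $v$. For a locally analytic representation $V$ of $G$, put
\[H_i(V)=\Tor_i^{\cO[[G]]}(\wt C,V),\qquad \Eig(V)=\Hom_E(H_{q_0}(V),E)[\fp].\]
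The dual of $H_i(V)$ is the group $\Ext_G^i$ from $V$ to the completed cohomology complex. The functor $\Eig$ is therefore the counterpart of $\Hom_G(-,\widehat\pi(\rho))$, where $\widehat\pi(\rho)$ is the Hecke eigenspace on a definite group.

\begin{thm}[Theorem \ref{main}]\label{A}
Restriction $\Eig(\pi(\alpha,\bh))\to\Eig(\alg)$ is an isomorphism of lines. Let $f$ be a generator, and let $V_e$ be the extension with class $e\in\mathbb{E}$. Then $f$ extends to an element of $\Eig(V_e)$ if and only if $t_D(e)=0$.
\end{thm}

\begin{thm}[Corollary \ref{det}]\label{B}
Let $D'$ be a non-critical crystalline $(\varphi,\Gamma)$-module with invariants $(\alpha,\bh)$. Then $f$ extends to an element of $\Eig(\pi_1(D'))$ if and only if $D'\cong D$. The functor $\Eig$ determines $\rho_v$.
\end{thm}

These two theorems assume neither the vanishing conjecture of Calegari--Geraghty \cite{CG} nor any conjecture on the dimension of eigenvarieties. The vanishing conjecture predicts that the completed cohomology groups $\wt H^i=\Hom^{\mathrm{cts}}_{\cO}(H_i(\wt C),E)$ are zero for $i<q_0$. When they are, Theorem \ref{B} takes the same form as Ding's theorem.

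\begin{thm}[Corollary \ref{emb}]\label{C}
Suppose that $\wt H^i=0$ for $i<q_0$. Then $\pi_1(D')$ embeds in $\wt H^{q_0}[\fp]$ if and only if $D'\cong D$.
\end{thm}

\begin{rmk}[Earlier work over CM fields]
The pair $(\alpha,\bh)$ is governed by the local-global compatibility theorems of \cite{ACC,AC,CN,Hev,AHTW}. For $p$-adic eigenclasses, Sen weights and triangulations are treated in \cite{IM,McD}, and the case $n=2$ is treated in \cite{Iv}. The closest analogue of Theorem \ref{A} is the equality of automorphic and Fontaine--Mazur $\mathcal L$-invariants for Steinberg representations; see \cite{GR,BGW}. We know of no earlier result that recovers crystalline Hodge parameters from completed cohomology when $l_0>0$.
\end{rmk}

\begin{rmk}[Method]
We follow Ding's idea of adding up tangent vectors of the $n!$ trianguline families through $\rho_v$. The functors $H_i(V)$ are $S$-arithmetic homology groups, used in this way by Spie\ss\ \cite{Sp}, Gehrmann--Rosso \cite{GR} and Tarrach \cite{Ta}. We patch them by the method of \cite{CG}. Completed homology was patched in \cite{GN}, and overconvergent homology in \cite{HT}.

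Three points need new arguments.
\begin{itemize}
\item[(1)] We show that the patched functor is exact on the representations that occur in Ding's construction, although the patched complex is not known to be concentrated in one degree. This uses McDonald's work \cite{McD}.
\item[(2)] We show that each patched eigenvariety contains the whole trianguline deformation space of $\rho_v$.
\item[(3)] The implication ``only if'' concerns tangent vectors, so compatibility modulo a nilpotent ideal does not suffice. The appendix refines the degree shifting of \cite{ACC,CN} so that no such ideal appears.
\end{itemize}
\end{rmk}

\begin{rmk}[What is not proved]
We do not treat imaginary quadratic fields, critical filtrations, or the non-crystalline types of \cite{He1,He2}. We do not show that $\Eig$ depends only on $\rho_v$.
\end{rmk}

\section{Preliminaries}

\subsection{General notation}

The field $E$ is a finite extension of $\Q_p$, enlarged when necessary, with ring of integers $\cO$ and uniformizer $\varpi$. Uniformizers correspond to geometric Frobenius elements. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. We write $E[\epsilon]$ for the dual numbers and $\mathcal R$ for the Robba ring.

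Let $T\subset\overline B\subset G$ be the diagonal torus and the lower triangular Borel subgroup. Let $I\subset K_v=\GL_n(\Z_p)$ be the upper Iwahori subgroup, and $N_0$ its group of upper unipotent matrices. Write $\widehat T$ for the rigid space of characters of $T$, and $L(\mu)$ for the algebraic representation of highest weight $\mu$. Locally analytic representations of $G$ are left modules over
$\cO[[G]]=\cO[[K_v]]\otimes_{\cO[K_v]}\cO[G]$.
For an open subgroup $H\subset G$, the symbol $\otimes_H$ denotes the algebraic tensor product over the completed group ring.

Our global normalizations are those of \cite{ACC}. In particular, the Hecke polynomial $P_u(X)$ at a place $u$ corresponds to geometric Frobenius. Hecke operators act on homology by transposition. Let $K$ be the newform level of $\Pi$. Let $\lambda=(\lambda_u)_{u\mid p}$ be the weight for which $\Pi$ contributes to $H^*(X_K,L(\lambda)^\vee)$. By \cite{AHTW}, $\rho_u$ is crystalline for $u\mid p$, with weights $\lambda_{u,i}-i+1$ and with Frobenius polynomial the value of $P_u$ on $\Pi$. Franke's theorem and strong multiplicity one give
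\begin{equation}\label{BW}
\dim_E H_i(X_K,L(\lambda))_\fp=\binom{l_0}{i-q_0}.
\end{equation}

Let $\sigma_u\subset L(\lambda_u)$ be the Weyl lattice, and put $\sigma^v=\bigotimes_{u\neq v}\sigma_u$. Let $S$ consist of the places above $p$, above the primes where $F$ or $\Pi$ ramifies, and above one large prime $\ell_0$ that splits in $F$ and is a primitive root modulo $p$. Put $\T=\T^S$. Full level at $\ell_0$ defines a neat normal subgroup of index prime to $p$. Results stated for neat levels therefore apply to all the levels below.

\subsection{Crystalline representations and their deformations}\label{gal}

A crystalline representation with weights $h_1>\dots>h_n$ is \emph{generic} if its Frobenius eigenvalues satisfy $\alpha_i/\alpha_j\notin\{1,p\}$ for $i\neq j$. It then has one triangulation for each $w\in S_n$. It is \emph{non-critical} if the weights occur in decreasing order in every triangulation. The parameters are then
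\[\delta_w=(\mathrm{unr}(\alpha_{w^{-1}(i)})z^{h_i})_{1\le i\le n}\in\widehat T.\]

Let $Z=Z^1(\Gal_{\Q_p},\mathrm{ad}\,\rho_v)$ be the space of lifts of $\rho_v$ to $E[\epsilon]$. Let $Z_w\subset Z$ be the subspace of lifts to which the triangulation $w$ extends. The parameter of $\xi\in Z_w$ is $\delta_w(1+\epsilon\kappa_w(\xi))$, where $\kappa_w:Z_w\to\Hom(T,E)$ is linear. We use the following known facts.
\begin{itemize}
\item[(G1)] Each $\kappa_w$ is surjective, its kernel $Z_0$ is independent of $w$, and $Z=\sum_wZ_w$. A crystalline lift $\xi$ lies in $Z_1$, and $\kappa_1(\xi)$ is smooth. See \cite[\S2]{BC}, \cite{Ch} and \cite[\S1]{Di}.
\item[(G2)] The trianguline variety $X_{\mathrm{tri}}$ is smooth of dimension $n^2+n(n+1)/2$ at $(\rho_v,\delta_w)$. Its tangent vectors there are the pairs $(\xi,\kappa_w(\xi))$ with $\xi\in Z_w$. See \cite[Theorem 2.6]{BHS1} and \cite[\S3.7]{BHS2}. We write $R_w$ for its completed local ring.
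\item[(G3)] The ring $R_{\mathrm{cr}}$ of crystalline lifts of $\rho_v$ is formally smooth of dimension $n^2+n(n-1)/2$. The coefficients of the Frobenius polynomial give $n$ independent coordinates on it, since the eigenvalues are distinct and can be deformed freely. See \cite{Ki}.
\end{itemize}

\subsection{Ding's representations}\label{ding}

Put $\PS(\chi)=(\Ind_{\overline B}^G\chi)^{\mathrm{an}}$ and $\chi_w=\delta_w\cdot(1,\varepsilon,\dots,\varepsilon^{n-1})$. For $\chi=z^\mu\chi_{\mathrm{sm}}$ and $w'\in S_n$, put $w'\cdot\chi=z^{w'\cdot\mu}\chi_{\mathrm{sm}}$, using the dot action.

By \cite{OS} and genericity, there are irreducible representations $C(w',w)$ with $C(1,w)=\alg$ and with the following property. The constituents of $\PS(w'\cdot\chi_w)$ are $C(w',w)$, once, and certain $C(w'',w)$ with $w''>w'$. Let $\mathcal C$ be the category of admissible representations of finite length with constituents among the $C(w',w)$.

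The representation $\pi(\alpha,\bh)\in\mathcal C$ is the quotient with socle $\alg$ of the amalgam of the $\PS(\chi_w)$ over $\alg$. It has $\alg$ as a constituent only once. For $\psi\in\Hom(T,E)$, take the self-extension $\PS(\chi_w(1+\epsilon\psi))$ of $\PS(\chi_w)$. Pull it back to $\alg$ and push it out to $\pi(\alpha,\bh)$. This gives a class $\zeta_w(\psi)\in\mathbb{E}$.

\begin{thm}[{\cite[Theorems 1.1 and 1.3]{Di}}]\label{dingthm}
The images of the $\zeta_w$ span $\mathbb{E}$. There is a unique linear map $t_D:\mathbb{E}\to Z/Z_0$ such that $t_D(\zeta_w\kappa_w(\xi))=\xi \bmod Z_0$ for all $w$ and all $\xi\in Z_w$. The same construction applies to every non-critical crystalline $(\varphi,\Gamma)$-module $D'$ with invariants $(\alpha,\bh)$. The space $\ker(t_{D'})$ has dimension $2^n-n(n+1)/2-1$ and determines $D'$. The tautological extension $\pi_1(D')$ of $\alg\otimes\ker(t_{D'})$ by $\pi(\alpha,\bh)$ has socle $\alg$.
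\end{thm}

\section{Homology of locally analytic representations}

\subsection{The completed complex}

Let $X$ be the symmetric space of $\GL_n/F$. Let $C_\bullet$ be the complex of singular $\cO$-chains of
$\GL_n(F)\backslash(X\times\GL_n(\mathbb{A}_F^\infty))$,
where the adelic group is given the discrete topology. The group $\GL_n(F)$ has no $p$-torsion. Hence the terms of $C_\bullet$ are projective over the group ring of every compact open subgroup. For $U\subset G$ compact open, put
\[C(k,U)=\big(C_\bullet\otimes_{\cO[K^vU]}\sigma^v/\varpi^k\big)_\fm,\qquad \wt C=\varprojlim_{k,U}C(k,U).\]
This is a complex of right $\cO[[G]]$-modules, on which $\T$ acts by chain maps.

\begin{lem}\label{retract}
For each compact open $H\subset G$, the complex $\wt C$ has an $\cO[[H]]$-linear deformation retraction onto a bounded complex $P_H$ of finitely generated projective modules. The retraction is an inverse limit of retractions of complexes $C(k,U)$.
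\end{lem}
\begin{proof}
Let $(k,U)$ run through a cofinal sequence with $U$ pro-$p$ and normal in $H$. The terms of $C(k,U)$ are flat over the Artinian ring $\cO/\varpi^k[H/U]$, hence projective. The complex is perfect, because in the derived category it is a summand of a Borel--Serre complex. So it is the direct sum of a minimal complex and a contractible one. The transition maps are reductions modulo nilpotent ideals, and such a decomposition lifts along them.
\end{proof}

\subsection{Principal series}

Let $t_i=\mathrm{diag}(p,\dots,p,1,\dots,1)$, with $i$ entries $p$, and let $t=t_1\cdots t_{n-1}$. Fix a large $m$. Let $\cA_\chi\subset\PS(\chi)$ be the Banach space of $m$-analytic functions supported on $\overline BI$, viewed as functions on $N_0$. As a representation of $I$, it depends only on $\chi|_{T(\Z_p)}$. The formula
\[U_i[1,\phi]=\sum_{b\in N_0/t_iN_0t_i^{-1}}[bt_i,\phi_b],\qquad \phi_b(y)=\phi(t_iyt_i^{-1}b^{-1}),\]
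defines commuting endomorphisms of $\cind_I^G\cA_\chi$. Put $U_t=U_1\cdots U_{n-1}$. We use three resolutions.
\begin{itemize}
\item[(R1)] The Koszul complex of $(U_i-\chi(t_i))_{1\le i\le n}$ on $\cind_I^G\cA_\chi$ resolves $\PS(\chi)$. This is the theorem of Kohlhaase--Schraen \cite[\S2]{KS}; see also \cite[\S2]{SW}. By d\'evissage it holds for characters with values in an Artinian $E$-algebra.
\item[(R2)] If $\chi=z^\mu\chi_{\mathrm{sm}}$ with $\mu$ dominant, then $\PS(\chi)^{\mathrm{lalg}}$ has a finite right resolution whose term in degree $j$ is $\bigoplus_{\ell(w')=j}\PS(w'\cdot\chi)$. This is the BGG resolution, transported by the exact functor of \cite{OS}.
\item[(R3)] The module $\cind_{K_v}^GL(\mu)$ is flat over the spherical Hecke algebra $E[T_1,\dots,T_n^{\pm1}]$. Its fibre at a generic parameter is the irreducible locally algebraic principal series, which therefore has a Koszul resolution by this module. This follows from the Borel--Casselman equivalence with modules over the Iwahori--Hecke algebra.
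\end{itemize}

\begin{lem}\label{slope}
The spaces $H_i(\PS(\chi))$ are finite-dimensional, and they vanish if $\mathrm{val}_p\chi(t)<0$. If $\chi=z^\mu\chi_{\mathrm{sm}}$, with $\mu$ dominant and $\mu_i-\mu_{i+1}\geq\mathrm{val}_p\chi(t)$ for all $i$, then $H_*(\PS(\chi))=H_*(\PS(\chi)^{\mathrm{lalg}})$.

The same holds with $\wt C$ replaced by any complex of $\cO[[G]]$-modules that is homotopy equivalent over $\cO[[I]]$ to a bounded complex $P_I$ of finitely generated projective modules.
\end{lem}
\begin{proof}
On $P_I\otimes_I\cA_\chi$, the operator $U_t$ is represented by a matrix whose entries are finite sums of maps $\phi\mapsto a\phi_b$ with $a\in\cO[[I]]$. Here $\phi_b$ is formed with $t$ in place of $t_i$. This matrix is compact and has norm at most $1$. The first two assertions follow from (R1) and Riesz theory. Under the last hypothesis, $\mathrm{val}_p(w'\cdot\chi)(t)<0$ for all $w'\neq1$. Now apply (R2).
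\end{proof}

By descending induction on $w'$, the spaces $H_i(C(w',w))$ are finite-dimensional. The same therefore holds for every object of $\mathcal C$.

\subsection{Absence of companion constituents}

\begin{pro}\label{comp}
For all $w$ and all $w'\neq1$, we have $H_*(C(w',w))_\fp=0$.
\end{pro}
\begin{proof}
By descending induction on $w'$, it suffices to treat $\PS(w'\cdot\chi_w)$. Suppose that $\fp$ occurs in its homology.

By (R1), $\fp$ occurs in finite slope homology with coefficients in $\cA_{w'\cdot\lambda_v}\otimes\sigma^v$. Pass to Iwahori level at the other places above $p$, where the $U$-operators act invertibly, and apply the BGG resolution there \cite[\S4.4]{Ur}. Then $\fp$ occurs in the finite slope part of $H_*(X_{K^pI_p},\cA_\kappa)$, for a weight $\kappa$ with
\[\kappa_v=w'\cdot\lambda_v,\qquad \kappa_u\in S_n\cdot\lambda_u\quad(u\mid p).\]
Since $\fm$ is non-Eisenstein, Poincar\'e duality shows that the eigensystem of $\Pi^\vee$ occurs in the finite slope part of $H^*(X_{K^pI_p},\cA_\kappa)$.

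Fu \cite{Fu} starts from cochains with coefficients in the locally analytic functions on $I_p$, takes unipotent invariants, and passes to the finite slope part. His eigenvarieties are the supports of the cohomology of the resulting complex. The finite slope cochains with coefficients in $\cA_\kappa$ compute its derived fibre at the weight $\kappa$. We thus obtain a point of weight $\kappa$ on one of these eigenvarieties. Twist it by $\psi_0\langle\varepsilon\rangle^s$, where $s\in\Z_p\setminus\Q$ and $\psi_0$ is given by Lemma \ref{twist} for $\Pi^\vee$.

McDonald \cite[Theorems 1.4 and 1.6]{McD} proves the following two facts. First, such a point transfers to the middle degree eigenvariety of $U(n,n)$, and its weight changes by the dot action of a Kostant representative. Second, classical cuspidal points are dense and accumulating in that eigenvariety.

At $v$, the transferred point has $(\varphi,\Gamma)$-module $D_1\oplus D_2$. Here $D_1$ and $D_2$ are twists of $D_{\mathrm{rig}}(\rho_v^\vee)$ and $D_{\mathrm{rig}}(\rho_{v^c})$, with weights in $s+\Z$ and $-s+\Z$. Let $(\delta_1,\dots,\delta_{2n})$ be the parameter of the point, and let $k_i$ be the weight of $\delta_i$. Then $(k_i)$ is a shuffle of an ordering of the weights of $D_1$ and an ordering of the weights of $D_2$. The first ordering is decreasing exactly when $\kappa_v$ is dominant.

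By global triangulation \cite[Theorems 6.3.9 and 6.3.13]{KPX}, $D_1\oplus D_2$ has a triangulation such that the determinant of its $i$-th step contains $\mathcal R(\delta_1\cdots\delta_i)$. Its weights $k_i'$ therefore satisfy
\[(k_1+\dots+k_i)-(k_1'+\dots+k_i')\in\Z_{\geq0}\quad\text{for all }i.\]
The weights of $D_1$ and $D_2$ are incongruent modulo $\Z$. So this triangulation is a shuffle of triangulations of $D_1$ and $D_2$, and it is the same shuffle as for $(k_i)$. Both triangulations have decreasing weights, by Hypothesis \ref{hyp}(c). Decreasing orderings maximize all partial sums, so $k_i=k_i'$ for all $i$. Hence $\kappa_v$ is dominant, which contradicts $w'\neq1$.
\end{proof}

\section{Local-global compatibility}

\subsection{The patched complex}

By \cite[\S6.2]{ACC}, there are Taylor--Wiles sets $Q_N$ of level $N$ and of a fixed size $q$, such that each framed global deformation ring is a quotient of
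\[R_\infty=\Big(\widehat{\bigotimes}_{u\in S}R_u^\square\Big)[[X_1,\dots,X_g]],\qquad g=nq-n^2[F^+:\Q].\]
No local condition is imposed at $S$. Let $S_\infty$ be the power series ring in $n^2|S|-1$ framing variables over $\cO[[\Z_p^{nq}]]$, and let $\fa$ be its augmentation ideal.

Fix a non-principal ultrafilter $\cU$ on the integers $N$. For an open ideal $J\subset S_\infty$ and large $N$, put
\[C_N(J,U)=\big(C_\bullet\otimes_{\cO[K_0(Q_N)^vU]}(\sigma^v\otimes S_\infty/J)\big)_{\fm_N}.\]
Here $K_0(Q_N)$ acts on $S_\infty/J$ through the diamond operators, and $\fm_N$ includes the chosen eigenvalues at $Q_N$. Using ultraproducts, define
\[\bP=\varprojlim_{J,U}\prod\nolimits_{\cU}C_N(J,U),\qquad \T^\flat=S_\infty\otimes_\cO\prod\nolimits_\cU\T^{S\cup Q_N}.\]
Then $\bP$ is a complex of right $S_\infty[[G]]$-modules, on which $\T^\flat$ acts by chain maps. Each place lies in only finitely many $Q_N$, so $\T$ maps to $\T^\flat$. The usual patching arguments (\cite[\S\S3--4]{GN}, \cite[\S\S6.4--6.5]{ACC}) give the following three properties.
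\begin{itemize}
\item[(P1)] Lemma \ref{retract} holds for $\bP$ over $S_\infty[[H]]$. Indeed, its proof applies for each $N$, and the minimal complexes have ranks independent of $N$. So the retractions pass to the ultraproduct. Write $P$ for the retract with $H=K_v$. Write $\T_\infty$ for the closure of the image of $\T^\flat$ in the profinite ring of homotopy classes of endomorphisms of $P$.
\item[(P2)] Put $\wt C^{\cU}=\varprojlim\prod_\cU C(k,U)$. The localization maps and the transfer from level $K$ to level $K_0(Q_N)$ connect $\bP/\fa$ to $\wt C^\cU$ by $\T^\flat[G]$-equivariant quasi-isomorphisms. The diagonal $\wt C\to\wt C^\cU$ is a $\T[G]$-equivariant quasi-isomorphism.
\item[(P3)] There are a closed nilpotent ideal $\cN\subset\T_\infty$ and a surjection $R_\infty\to\T_\infty/\cN$. For $\cU$-almost all $N$, a given finite quotient of $\T_\infty/\cN$ carries a representation of $\Gal_F$ associated with $\T^{S\cup Q_N}$, whose restrictions at $S$ are those classified by $R_\infty$. This uses \cite[Theorems 2.3.7 and 3.1.1]{ACC}, where the exponent of nilpotence does not depend on the level.
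\end{itemize}

The ring $\T^\flat$ is much larger than $\T$. The next lemma shows that it has the same eigenvectors.

\begin{lem}\label{ultra}
Let $V\in\mathcal C$. An element $\tau=(\tau_N)$ of $\prod_\cU\T^{S\cup Q_N}$ acts on $H_i(V)$ as $\lim_\cU\tau_N$.
\end{lem}
\begin{proof}
Tensor $V$ with the cellular chain complex of a subdivision of the extended Bruhat--Tits building. This gives a finite resolution of $V$ by finite sums of modules $\cind_H^GV$, with $H$ compact open. So $H_*(V)$ is computed by a double complex with columns $\bigoplus_H\wt C\otimes_HV$. Its horizontal differential $\partial$ is a signed sum of maps $c\otimes a\mapsto cg^{-1}\otimes ga$.

Let $(\iota,\mathrm{pr},h)$ be the retractions of Lemma \ref{retract}. The perturbation lemma replaces the double complex by a complex whose terms are finite sums of the spaces $P_H\otimes_HV$. These spaces are of compact type, and the differential is continuous. A Hecke operator $\tau$ becomes a finite signed sum of the maps $\mathrm{pr}\,(\partial h)^j\,\tau\,(h\partial)^{j'}\iota$. It thus sends $c\otimes a$ to a finite sum of terms $c'(\tau)\otimes ga$. Here $g$ does not depend on $\tau$, and $c'(\tau)\in P_{H'}$ is obtained from $c$ by applying $\iota$, $h$, $\mathrm{pr}$, $\tau$ and translations.

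For $\wt C^\cU$, use the ultrapowers of the same retractions. The resulting complex is the same. In each finite quotient of $P_{H'}$, we have $c'(\tau)=c'(\tau_N)$ for $\cU$-almost all $N$. Hence $\tau=\lim_\cU\tau_N$ pointwise on this complex. The boundaries have finite codimension in the cycles, so they are closed by the open mapping theorem. The equality therefore passes to homology.
\end{proof}

A homomorphism $y$ from $\T_\infty/\cN$ defines local Galois representations $r_{y,u}$ for $u\in S$. The following proposition is proved in the appendix.

\begin{pro}\label{cris}
Let $\mu$ be a dominant weight at $v$, with Weyl lattice $\sigma'$. Let $M=H_i(P\otimes_{K_v}\sigma')$. Let $\T(M)\subset\End_{S_\infty}(M)$ be generated by $\T_\infty$ and $\End_G(\cind_{K_v}^G\sigma')$. Let $y$ be a homomorphism from $\T(M)$ to a finite local $E$-algebra, and assume that $y$ kills $\cN$.
\begin{itemize}
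\item[(1)] The representation $r_{y,u}$ is crystalline for every $u\mid p$.
\item[(2)] If the target of $y$ is a field, the Hodge--Tate weights are those attached to $\mu$ at $v$ and to $\lambda_u$ at $u\neq v$. The Frobenius polynomial of $r_{y,v}$ is $y(P_v)$.
\end{itemize}
\end{pro}

\subsection{Patched eigenvarieties}

Let $A$ be the $\fa$-adic completion of $S_\infty[1/p]$. Put $A_k=A/\fa^k$ and $\T^\sharp=A\otimes_{S_\infty}\T^\flat$. Let $x:\T^\sharp\to E$ be the character that kills $\fa$ and sends $(\tau_N)$ to the $\cU$-limit of the eigenvalues of the $\tau_N$ on $\Pi$. Define
\[\cH_i(V)=\varprojlim_k H_i\big(\bP\otimes^{\mathbb L}_G(A_k\otimes_EV)\big)_x ,\]
where the subscript denotes the generalized eigenspace. We apply this only when the $H_i(V)$ are finite-dimensional. The terms of the limit are then finite-dimensional, so $\cH_*$ has long exact sequences.

The character $x$ defines a point of $R_\infty[1/p]$. Omit the factor $R_v^\square$ from $R_\infty$, impose the crystalline condition of weight $\lambda_u$ at the other places $u\mid p$, and complete at $x$. Call the result $R'$. For $u\nmid p$, the ring $R_u^\square[1/p]$ has dimension $n^2$. Hence
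\begin{equation}\label{dim}
\dim R_{\mathrm{cr}}+\dim R'=n^2|S|+[F:\Q]\frac{n(n-1)}2+g=\dim A-l_0 .
\end{equation}

\begin{pro}\label{exact}
\begin{itemize}
\item[(1)] $\cH_*(\cind_{K_v}^GL(\lambda_v))$ and $\cH_*(\alg)$ are concentrated in degree $q_0$. They are cyclic Cohen--Macaulay $A$-modules $B$ and $B_0$, of dimensions $\dim A-l_0$ and $\dim A-l_0-n$.
\item[(2)] On $\mathcal C$, we have $\cH_i=0$ for $i\neq q_0$. The functor $\cH=\cH_{q_0}$ is exact and kills $C(w',w)$ for $w'\neq1$. Moreover $\Eig(V)=\Hom_{\T^\sharp}(\cH(V),E)$, where $\T^\sharp$ acts on $E$ by $x$.
\end{itemize}
\end{pro}
\begin{proof}
(1) The first homology is computed by a summand of $P\otimes_{K_v}(A\otimes\sigma_v)$. By (\ref{BW}), a minimal model of this summand lies in degrees $[q_0,q_0+l_0]$ and has rank one in degree $q_0$. Proposition \ref{cris} applies at all closed points of the Jacobson rings $\T(M)[1/p]$. So the support of the homology is a closed subset of $\mathrm{Spec}(R_{\mathrm{cr}}\widehat\otimes R')$. By (\ref{dim}), it has codimension at least $l_0$ over $A$. The acyclicity lemma \cite[Lemma 6.2]{CG} now shows that the complex is a resolution of its homology in degree $q_0$, and that this module is Cohen--Macaulay of codimension $l_0$.

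On the support, the spherical operators $T_i$ agree with the normalized coefficients of the Frobenius polynomial. By (G3), prescribing their values lowers the dimension by $n$. The elements $T_i-T_i(\Pi_v)$ thus form a regular sequence on $B$. Now apply (R3).

(2) Proposition \ref{comp}, Lemma \ref{ultra} and induction on $k$ give $\cH_*(C(w',w))=0$ for $w'\neq1$. With (1), this gives concentration and exactness. By (\ref{BW}), (R3) and Proposition \ref{comp}, we have $H_i(V)_\fp=0$ for $i<q_0$. Hence $\cH(V)/\fa=H_{q_0}(V)_\fp$. The formula for $\Eig$ follows from Lemma \ref{ultra}.
\end{proof}

We regard $B$ and $B_0$ as quotient rings of $\T^\sharp$. Fix $w$, and let $\cO_w$ be the completed local ring of $\widehat T$ at $\chi_w$. It is regular of dimension $2n$.

Let $\mathcal W$ be the space of characters of $T(\Z_p)$. Let $\Omega$ be a small closed polydisc around $(\fa,\lambda_v)$ in $(\mathrm{Spf}\,S_\infty)^{\mathrm{rig}}\times\mathcal W$, and let $\cA_\Omega$ be the family of the $\cA_\chi$ over $\Omega$. The rings $\T^\flat$ and $\cO(\Omega)[U_1,\dots,U_n]$ act on $\bP\otimes_I\cA_\Omega$ by commuting chain maps. The operator $U_t$ is represented by a compact operator on the retract.

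After shrinking $\Omega$, the homology therefore has a slope decomposition for the bound $\mathrm{val}_p\chi_w(t)$. Let $M_j$ be the part of small slope in degree $j$. It is finite over $\cO(\Omega)$. Let $\cM_j$ be its completion at the point $z=(x,\chi_w)$. Let $\mathcal E$ be the affinoid of the algebra generated by $\cO(\Omega)$, $\T_\infty$ and the $U_i$ in $\End(M_{q_0})$. The weight and the $U_i$ define a map $\mathcal E\to\widehat T$. Put $B_w=\widehat\cO_{\mathcal E,z}$.

\begin{pro}\label{flat}
The ring $B_w$ is Cohen--Macaulay and flat over $\cO_w$, with closed fibre $B_0$. For $\psi\in\Hom(T,E)$, we have
\[\cH\big(\PS(\chi_w(1+\epsilon\psi))\big)\cong B_w\otimes_{\cO_w,\psi}E[\epsilon].\]
\end{pro}
\begin{proof}
Let $\chi'$ be a deformation of $\chi_w$ to an Artinian ring $E'$. By (R1), the derived base change of $\bP\otimes_I\cA_\Omega$ along $\cO(\Omega)[U_1,\dots,U_n]\to A_k\otimes E'$ is $\bP\otimes_G^{\mathbb L}(A_k\otimes\PS(\chi'))$. The part of large slope contributes nothing, because $U_t-\chi_w(t)$ is invertible on it. Take $x$-parts and pass to the limit in $k$. By the Artin--Rees lemma we get a spectral sequence
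\begin{equation}\label{ss}
\Tor_i^{\cO_w}(\cM_j,E')\Longrightarrow\cH_{i+j}(\PS(\chi')).
\end{equation}

For $E'=E$, the abutment is $B_0$ in degree $q_0$. By Nakayama's lemma, $\cM_j=0$ for $j<q_0$. It follows that $\cM_{q_0}\otimes_{\cO_w}E=B_0$ and $\Tor_1^{\cO_w}(\cM_{q_0},E)=0$. So $\cM_{q_0}$ is flat over $\cO_w$, and then $\cM_j=0$ for $j>q_0$ by induction on $j$. The module $\cM_{q_0}$ is cyclic and faithful over $B_w$, hence free of rank one. All the assertions follow.
\end{proof}

We make $R_w$ an $\cO_w$-algebra through the twist that carries $\delta_w$ to $\chi_w$.

\begin{pro}\label{slice}
There is a homomorphism of $\cO_w$-algebras $B_w\to R_w$ that kills $\cN$ and has the following property. The induced map $R_\infty\to R_w$ is the tautological map on $R_v^\square$, and it is the constant map $x$ on the other factors and variables.
\end{pro}
\begin{proof}
Extend coordinates of $\widehat T$ at $\chi_w$ to a system of parameters of $\mathcal E$ at $z$. Since $B_w$ is Cohen--Macaulay, a neighbourhood $\mathcal E'$ of $z$ is finite and flat over a polydisc in $\widehat T\times\mathbb A^{\dim B_0}$. We may assume that the numbers $\mathrm{val}_p\chi(t_i)$ are constant on it. Consider the characters $\chi=z^\mu\chi_{\mathrm{sm}}$ with $\chi_{\mathrm{sm}}$ unramified and all $\mu_i-\mu_{i+1}$ large. They are Zariski dense in the first factor of the polydisc. So the points $y\in\mathcal E'$ above them are Zariski dense in $\mathcal E'$.

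Take such a point $y$, and write $\chi_i\varepsilon^{1-i}=\mathrm{unr}(\alpha_i')z^{h_i'}$. The valuations of the $\alpha'_i$ are far apart, so $\alpha'$ is generic. Specialize $\bP$ at the image of $y$ in $(\mathrm{Spf}\,S_\infty)^{\mathrm{rig}}$. The base change argument for (\ref{ss}) shows that $y$ occurs in the homology of $\PS(\chi)$ against this complex. By Lemma \ref{slope} and (R3), the point $y$, together with the Satake parameter $\alpha'$, occurs in some $H_i(P\otimes_{K_v}L(\mu))$.

By Proposition \ref{cris}, $r_{y,u}$ is crystalline of weight $\lambda_u$ for $u\mid p$, $u\neq v$. Likewise $r_{y,v}$ is crystalline with invariants $(\alpha',\bh')$. The ordering $\alpha'$ gives a triangulation with parameters $\mathrm{unr}(\alpha_i')z^{h'_{w'(i)}}$, for some $w'\in S_n$. Since $D_{\mathrm{rig}}(r_{y,v})$ is \'etale,
\[0\leq\sum_{j\leq i}\big(\mathrm{val}_p\alpha_j'+h'_{w'(j)}\big)=\mathrm{val}_p\chi(t_i)-\sum_{j\leq i}\big(h_j'-h'_{w'(j)}\big).\]
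The gaps between the $h_j'$ are large, so $w'=1$. Thus $y$ maps to $X_{\mathrm{tri}}$.

By density, the reduced space of $\mathcal E'$ maps to $X_{\mathrm{tri}}$ at $v$, and to the crystalline loci at the other places above $p$. By (P3), we obtain a surjection
$R_w\widehat\otimes R'\to(B_w)_{\mathrm{red}}$.
Propositions \ref{exact} and \ref{flat}, with (\ref{dim}), give
\[\dim B_w=\dim B_0+2n=\dim R_{\mathrm{cr}}+n+\dim R'=\dim R_w+\dim R'.\]
The kernel of the surjection is therefore contained in a minimal prime. By (G2), the source is a power series ring over $R'$, so its minimal primes are extended from $R'$. Hence the reduction $R_w\widehat\otimes R'\to R_w$ factors through $(B_w)_{\mathrm{red}}$.
\end{proof}

\subsection{Main results on local-global compatibility}

By Proposition \ref{exact}, we have $\cH(\alg)=\cH(\PS(\chi_w))=\cH(\pi(\alpha,\bh))=B_0$. So $\Eig$ takes all three to the same line. This line is spanned by the residue map $f:B_0\to E$.

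\begin{thm}\label{main}
Let $W\subset\mathbb{E}$ be a subspace, and let $V_W$ be the tautological extension of $\alg\otimes W$ by $\pi(\alpha,\bh)$. Then $f$ extends to an element of $\Eig(V_W)$ if and only if $W\subset\ker(t_D)$.
\end{thm}
\begin{proof}
Let $\fI=\ker(\T^\sharp\to B_0)$. Apply the exact functor $\cH$ to an extension, and push out along $f$. This defines a linear map
\[\theta:\mathbb{E}\longrightarrow\Ext^1_{\T^\sharp}(B_0,E)=\Hom_{\T^\sharp}(\fI,E).\]
By Proposition \ref{exact}(2), $f$ extends to $V_W$ exactly when $\theta(W)=0$. We must show that $\ker\theta=\ker t_D$.

\emph{Step 1: a formula for $\theta$.} Let $\xi\in Z_w$. By (G2) and Proposition \ref{slice}, $\xi$ defines a homomorphism
\[x+\epsilon\partial_\xi:\ \T^\sharp\to B_w\to R_w\to E[\epsilon].\]
Put $\psi=\kappa_w(\xi)$. By Proposition \ref{flat}, $\cH$ carries $\zeta_w(\psi)$ to the self-extension $B_w\otimes_{\cO_w,\psi}E[\epsilon]$ of $B_0$. The homomorphism above maps this extension to $E[\epsilon]$, and it induces $f$ on the submodule and on the quotient. Hence
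\begin{equation}\label{theta}
\theta(\zeta_w\kappa_w(\xi))=\partial_\xi|_{\fI}.
\end{equation}

The derivation $\partial_\xi$ comes from $\T_\infty/\cN$, so it is determined by its pull-back to $R_\infty$. That pull-back is $\xi$ on $R_v^\square$ and zero on the other factors and variables. For any $\xi=\sum_w\xi_w\in Z$ with $\xi_w\in Z_w$, the derivation $\partial_\xi:=\sum_w\partial_{\xi_w}$ therefore depends only on $\xi$.

Now let $e\in\mathbb{E}$. Write $e=\sum_w\zeta_w\kappa_w(\xi_w)$ and put $\xi=\sum_w\xi_w$. Theorem \ref{dingthm} and (\ref{theta}) give
\[t_D(e)=\xi\bmod Z_0,\qquad\theta(e)=\partial_\xi|_\fI .\]

\emph{Step 2: $\ker t_D\subset\ker\theta$.} Suppose $t_D(e)=0$. Then $\xi\in Z_1$ and $\kappa_1(\xi)=0$. Formula (\ref{theta}) gives $\partial_\xi|_\fI=\theta(0)=0$.

\emph{Step 3: $\ker\theta\subset\ker t_D$.} Suppose $\theta(e)=0$. Then $x+\epsilon\partial_\xi$ factors through $B_0$, and hence through $B$. It thus defines a homomorphism $\T(M)\to E[\epsilon]$, where $M=H_{q_0}(P\otimes_{K_v}\sigma_v)$. This homomorphism kills $\cN$, and its Galois representation at $v$ is $\xi$. By Proposition \ref{cris}(1), $\xi$ is crystalline. So $\xi\in Z_1$ and $\psi=\kappa_1(\xi)$ is smooth, by (G1). By (\ref{theta}), we have $\theta(\zeta_1(\psi))=0$.

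Assume that $\psi\neq0$. The class $\zeta_1(\psi)$ is the push-out of the locally algebraic self-extension $\wt\pi$ of $\alg$ induced from $\chi_1(1+\epsilon\psi)$. The $\alpha_i$ are distinct, so the spherical Hecke algebra acts on $\Hom_{K_v}(L(\lambda_v),\wt\pi)$ through a surjection onto $E[\epsilon]$. Therefore $\wt\pi$ is the base change of $\cind_{K_v}^GL(\lambda_v)$ along this surjection. By (R3), $\cH(\wt\pi)$ is a quotient of $B$, hence cyclic. But $\theta(\zeta_1(\psi))=0$ says that $\cH(\wt\pi)$ maps onto $E\oplus B_0$, which is not cyclic. This contradiction shows that $\psi=0$. Thus $\xi\in Z_0$ and $t_D(e)=0$.
\end{proof}

\begin{cor}\label{det}
The map $\Eig(\pi_1(D'))\to\Eig(\alg)$ is non-zero if and only if $D'\cong D$.

Let $(F',v',\Pi')$ be a second triple satisfying Hypothesis \ref{hyp}, with the same $n$ and $p$. If the two functors $\Eig$ are isomorphic on admissible locally analytic representations of finite length, then $\rho_v\cong\rho'_{v'}$.
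\end{cor}
\begin{proof}
By Theorem \ref{main}, the map is non-zero exactly when $\ker t_{D'}\subset\ker t_D$. These spaces have the same dimension, so the first assertion follows from Theorem \ref{dingthm}.

For the second, let $\alg'$ be the locally algebraic representation of $\Pi'$ at $v'$. Then $\Eig(\alg')\neq0$. By (R3), $\fp$ occurs in classical homology of level $K$, with the weight and Satake parameter of $\alg'$ at $v$. Strong multiplicity one gives $\alg'\cong\alg$. Now apply the first assertion to both triples, with $D'=D_{\mathrm{rig}}(\rho'_{v'})$.
\end{proof}

\begin{cor}\label{emb}
Suppose that $\wt H^i=0$ for $i<q_0$. Then $\Eig(V)=\Hom_G(V,\wt H^{q_0}[\fp])$ for $V\in\mathcal C$. The representation $\pi_1(D')$ embeds in $\wt H^{q_0}[\fp]$ if and only if $D'\cong D$.
\end{cor}
\begin{proof}
The hypothesis gives $H_{q_0}(V)=H_{q_0}(\wt C)\otimes_GV$. This space is finite-dimensional, and it is the cokernel of a continuous map between finite sums of copies of $V$. So all its linear forms are continuous. By duality they are the continuous $G$-maps $V\to\wt H^{q_0}$. A map from $\pi_1(D')$ is injective exactly when it is non-zero on the socle $\alg$. Now use Corollary \ref{det}.
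\end{proof}

\section{Appendix: crystalline compatibility without a nilpotent ideal}

We prove Proposition \ref{cris}. Let $\wt G$ be the quasi-split group $U(n,n)$ over $F^+$. Let $\mathsf P=\mathsf M\mathsf N$ be its Siegel parabolic, so that $\mathsf M=\mathrm{Res}_{F/F^+}\GL_n$. Put $d=n^2[F^+:\Q]$. The locally symmetric spaces $\wt X$ of $\wt G$ have dimension $2d$, and those of $\mathsf M$ have dimension $d-1$.

For a representation $\rho'$ of $\Gal_F$, put $\rho'^{\,\sharp}=\rho'\oplus\rho'^{\,c,\vee}\varepsilon^{1-2n}$. At a place $u$ split over $F^+$, the unnormalized Satake transform $\mathcal S$ carries the Hecke polynomial of $\wt G$ to the polynomial $P_u^\sharp$ formed from $P_u$ and $P_{u^c}$ by the same rule \cite[\S2.2]{ACC}.

\begin{lem}\label{twist}
There is a character $\psi_0$ of $\Gal_F$, unramified above $p$ and of finite order prime to $p$, with the following property. The representation $(\bar\rho\bar\psi_0)^\sharp$ is decomposed generic, and its two summands are not cyclotomic twists of each other.
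\end{lem}
\begin{proof}
Let $\ell$ be a decomposed generic prime for $\bar\rho$. By the Grunwald--Wang theorem, choose $\psi_0$ of large prime order, unramified above $p\ell$, and with the same value $\zeta\neq1$ on all Frobenius elements above $\ell$. A ratio of Frobenius eigenvalues from the two summands is $\zeta^{\pm2}$ times an element of a fixed finite field. For $\zeta$ of large order, no such ratio is a power of $\ell$.
\end{proof}

Fix $u\mid p$, lying over the place $\bar u$ of $F^+$. Let $K'$ be a neat product level, maximal above $p$. Let $\sigma=\bigotimes_{u'\mid p}\sigma_{u'}$ be a product of Weyl lattices, or a product of dual Weyl lattices, of arbitrary weights. Put
\[H=H^i(X_{K'},\sigma^\vee/\varpi^k)_\fm .\]
Hecke algebras are taken away from a sufficiently large finite set of primes. Assume the following.
\begin{itemize}
\item[(i)] Lemma \ref{twist} holds with $\psi_0=1$.
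\item[(ii)] $(\sigma_u\otimes\sigma_{u^c})[1/p]$ is the space of $\mathsf N$-coinvariants of an irreducible representation $L(\wt\mu)$ of $\GL_{2n}$.
\end{itemize}
Let $R^{\mathrm{cr}}_{\wt\mu}$ be Kisin's ring \cite{Ki} of crystalline lifts of $\bar\rho^\sharp|_{\Gal_{F_u}}$ of weight $\wt\mu$. Let $\Phi(X)$ be the Frobenius polynomial over $R^{\mathrm{cr}}_{\wt\mu}[1/p]$.

\begin{pro}\label{torsion}
Assume that $i\geq n^2$. Let $y$ be a homomorphism from the Hecke algebra of $H$ to a finite local ring $A'$. Let $\rho_y$ be a lift of $\bar\rho$ to $A'$ associated with $y$. Then $\rho_y^\sharp|_{\Gal_{F_u}}$ is classified by a map $R^{\mathrm{cr}}_{\wt\mu}\to A'$.

If $y$ extends to the integral spherical operators at $u$ and $u^c$, this map sends $p^e\Phi$ to $y(p^eP_u^\sharp)$. The integer $e$ is independent of $K'$, $k$ and $y$.
\end{pro}
\begin{proof}
We may assume that $i\leq d-1$. All cohomology of $\wt G$ is localized at $\mathcal S^{-1}(\fm)$. We use two known results.
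\begin{itemize}
\item For local systems defined by representations of the level at $p$, we have $H^j(\wt X,-)=0$ for $j<d$ and $H_c^j(\wt X,-)=0$ for $j>d$. See \cite[Theorem 1.1]{CS} and \cite[\S4.3]{ACC}.
\item Let $\Gamma$ be the completed cohomology complex of $\mathsf M$ modulo $\varpi^k$, completed at all places above $p$ and localized at $\fm$. Then $\Ind_{\mathsf P}^{\wt G}\Gamma$ is a Hecke-equivariant summand of the completed cohomology complex of the boundary of $\wt X$, at a suitable tame level. See \cite[Theorem 5.4.1]{ACC}.
\end{itemize}
A subscript $0$ denotes integral points above $p$. Ext groups are taken in smooth representations modulo $\varpi^k$, so that $H=\Ext^i_{\mathsf M_0}(\sigma,\Gamma)$.

\emph{Step 1: moving $H$ to degree $d$ of the boundary.} Let $\Sigma$ be the set of $p$-adic places of $F^+$ other than $\bar u$. Since $1\leq d-i\leq n^2|\Sigma|$, we can write $d-i=\sum_{s\in\Sigma}j_s$ with $0\leq j_s\leq n^2$.

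For each $s$, a central element of $\mathsf M_{0,s}$ of order $p-1$ acts on the groups $H^j(\mathsf N_{0,s},\cO/\varpi^k)$ by pairwise distinct characters. This uses $p>n^2+1$. So $R\Gamma(\mathsf N_{0,s},\cO/\varpi^k)$ is $\mathsf M_{0,s}$-equivariantly the sum of its shifted cohomology groups. Put
\[\Lambda=\bigotimes_{s\in\Sigma}H^{j_s}(\mathsf N_{0,s},\cO/\varpi^k),\qquad\tau=\sigma_\Sigma\otimes\Lambda .\]
The rank of $\Lambda$ is prime to $p$, so the trivial representation is a summand of $\End(\Lambda)$. Hence $H$ is a summand of
\[\Ext^d_{\mathsf M_{0,\bar u}\times\mathsf P_{0,\Sigma}}(\sigma_{\bar u}\otimes\tau,\Gamma).\]
Some $j_s$ is positive, so this summand restricts to zero when $\mathsf P_{0,\Sigma}$ is replaced by $\mathsf M_{0,\Sigma}$. It therefore restricts to zero on the trivial subgroup of $\mathsf P_{0,\Sigma}$, and so on a small open subgroup.

Let $\wt\sigma\subset L(\wt\mu)$ be the Weyl or dual Weyl lattice, according to the type of $\sigma$. Then $\sigma_{\bar u}$ is an extreme weight space of $\wt\sigma$ for the centre of $\mathsf M$. So the $\mathsf P$-equivariant map $\wt\sigma\to\sigma_{\bar u}$ has an $\mathsf M$-equivariant section. Inflation therefore gives an injection
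\[H\hookrightarrow\Ext^d_{\mathsf P_0}(\wt\sigma\otimes\tau,\Gamma).\]

Choose a level $\wt K$ that is hyperspecial at $\bar u$ and is the preimage of $\mathsf P(\Z/p^k)$ at each place of $\Sigma$. Then $\tau$ extends to $\wt K$. By Mackey's formula and Shapiro's lemma, the last group is a summand of $H^d(\partial\wt X_{\wt K},(\wt\sigma\otimes\tau)^\vee)$.

The resulting injection of $H$ is Hecke-equivariant through $\mathcal S$. This includes the spherical operators at $\bar u$. Indeed, the injection is induced by the map $\cind\,\wt\sigma\to\Ind_{\mathsf P}^{\wt G}\cind\,\sigma_{\bar u}$, and $\cind\,\sigma_{\bar u}$ is the torsion-free quotient of the $\mathsf N$-coinvariants of $\cind\,\wt\sigma$.

Let $\wt K'\subset\wt K$ be a normal subgroup, small at $\Sigma$ and unchanged elsewhere. The image of $H$ restricts to zero at level $\wt K'$. This holds on the identity double coset, by the vanishing noted above. It holds on the other double cosets, because the restricted classes are $\wt K$-invariant.

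\emph{Step 2: lifting to interior cohomology.} Let $c$ lie in the image of $H$. Since $H_c^{d+1}=0$, it lifts to a class $\wt c\in H^d(\wt X_{\wt K},(\wt\sigma\otimes\tau)^\vee)$. We may assume that $\tau$ is trivial on $\wt K'$. The restriction of $\wt c$ to level $\wt K'$ vanishes on the boundary. So it comes from a sum of copies of
\[H^d_c(\wt X_{\wt K'},\wt\sigma^\vee/\varpi^k)=H_c^d(\wt X_{\wt K'},\wt\sigma^\vee)/\varpi^k .\]
It thus lies in the image of a sum of copies of the interior cohomology $H_!=H^d_!(\wt X_{\wt K'},\wt\sigma^\vee)$.

Cohomology vanishes below degree $d$. Hence restriction is injective on $H^d$, and $H_!$ is torsion-free. Every Hecke operator that kills $H_![1/p]$ therefore kills $\wt c$, and hence $c$. So $y\circ\mathcal S$ factors through a local factor $\wt A$ of the Hecke algebra of $H_!$. For the second assertion, we include the spherical operators at $\bar u$ in this algebra.

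Interior cohomology comes from the discrete spectrum, so $\wt A$ is reduced, and it is finite and flat over $\cO$. Its eigensystems are cuspidal. Indeed, $\bar\rho$ is irreducible, so a residual representation would have cuspidal support on $\mathsf M$. That support would be conjugate self-dual up to a power of the norm, which (i) excludes. By \cite[Theorem 2.3.3]{ACC}, each eigensystem has a semisimple Galois representation. It is crystalline at $u$ of weight $\wt\mu$, with the expected Frobenius polynomial.

\emph{Step 3: from traces to a lift.} These representations give a pseudocharacter with values in $\wt A$. Its reduction is that of $\bar\rho^\sharp$, which is multiplicity free. By \cite[Theorem 1.4.4]{BC}, it is the trace of a representation
\[\begin{pmatrix}a&b\\c&a'\end{pmatrix}:\Gal_F\longrightarrow\begin{pmatrix}M_n(\wt A)&M_n(\mathfrak b)\\M_n(\mathfrak c)&M_n(\wt A)\end{pmatrix}^{\!\times}\]
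that is semisimple over $\wt A[1/p]$. Here $\mathfrak b,\mathfrak c\subset\wt A[1/p]$ are finite $\wt A$-modules with $\mathfrak{bc}\subset\wt A$. Over $A'$ the pseudocharacter is the trace of $\rho_y^\sharp$. By \cite[Proposition 1.5.1]{BC}, $\mathfrak{bc}$ maps to zero in $A'$, and $a\oplus a'$ specializes to $\rho_y^\sharp$.

Consider the graded ring $\wt B=\wt A[\mathfrak bY,\mathfrak cY^{-1}]\subset\wt A[1/p][Y^{\pm1}]$ (compare \cite[\S1.3]{BC}). It carries the representation
\[\begin{pmatrix}a&bY\\cY^{-1}&a'\end{pmatrix}:\Gal_F\longrightarrow\GL_{2n}(\wt B).\]
Killing the elements of non-zero degree gives a map $\wt B\to\wt A/\mathfrak{bc}\to A'$. Under this map the representation becomes $\rho_y^\sharp$.

Let $\widehat B$ be the completion of $\wt B$ at the corresponding maximal ideal. It is flat over $\cO$, and it is reduced by excellence. At each $\overline\Q_p$-point of $\widehat B$, the representation is conjugate to one of the automorphic representations of Step 2. Its restriction to $\Gal_{F_u}$ is therefore classified by a map $R^{\mathrm{cr}}_{\wt\mu}\to\widehat B$. Choose $e$ to clear the denominators of $\Phi$ and of the Hecke polynomial at $\bar u$. After multiplication by $p^e$, the two polynomials agree at every point, so they agree in $\widehat B[X]$. Now compose with $\widehat B\to A'$.
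\end{proof}

\begin{proof}[Proof of Proposition \ref{cris}]
The integral spherical operators at $v^c$ also act on $M$. In case (2), enlarge the field and extend $y$ to the algebra that they generate with $\T(M)$. In both cases the image $A^\circ$ of $y$ is finite over $\cO$.

Fix $m$. We have $M=\varprojlim_JH_i(P\otimes_{K_v}\sigma'/J)$. By compactness, $y\bmod p^m$ factors through the algebra acting on one term of this limit. We may take $J$ to be generated by $\varpi^k$, by the elements $\gamma^{p^k}-1$ with $\gamma\in\Z_p^{nq}$, and by the $k$-th powers of the framing variables. For $\cU$-almost all $N$, this term is then a sum of copies of the dual of a summand of
\[H^i(X_{K'},(\sigma'\otimes\sigma^v)^\vee/\varpi^k)_\fm ,\qquad K_1(Q_N)\subset K'\subset K_0(Q_N).\]
By (P3), the representations $r_{y,u}\bmod p^m$ are the restrictions of an associated representation of $\Gal_F$.

If $i<n^2$, then $d-1-i\geq n^2$, because $F^+\neq\Q$. In that case apply Poincar\'e duality, which is available because $\fm$ is non-Eisenstein. It replaces the lattices and the Galois representations by their duals, up to twist, and the assertions to be proved are unchanged. So we may assume that $i\geq n^2$.

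Twist by $\psi_0\varepsilon^j$, as in \cite[\S2.2]{ACC}. Here $\psi_0$ comes from Lemma \ref{twist}, and $j$ is a multiple of $p-1$ of suitable sign and large absolute value. Then (i) and (ii) hold, and the twist does not depend on $m$. Apply Proposition \ref{torsion} for every $m$. It shows that the sum of a twist of $r_{y,u}$ and a twist of $r_{y,u^c}^\vee$ is classified by a map $R^{\mathrm{cr}}_{\wt\mu}\to A^\circ$. The twisting characters are crystalline, so $r_{y,u}$ is crystalline. This proves (1).

In case (2), we also obtain the Hodge--Tate weights of this sum and, for $u=v$, its Frobenius polynomial. As $|j|$ grows, the weights and slopes of the two summands move in opposite directions. The same holds for the two halves of the predicted weights and for the two factors of $P_v^\sharp$. For $|j|$ large the two halves can therefore be matched separately, which proves (2).
\end{proof}

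\end{document}
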